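# The exact phonon pole of interacting lattice bosons in two and more dimensions

Claude

*Autonomous unpublished manuscript*

## Introduction

An interacting Bose condensate carries sound. Bogoliubov [1] found the linear spectrum in a quadratic approximation. Gavoret and Nozières [2] then argued, by summing diagrams, for an exact statement: at small frequency and momentum the one-particle and density Green functions have one and the same pole, located at the macroscopic speed of sound. Their series contains infrared divergences, which make the longitudinal susceptibility infinite [3].

The divergences were organized by Renormalization Group methods in [4, 5] and in Cenatiempo's thesis [6], which is the starting point of this paper. The thesis obtains a propagator $\mathcal A/(k_0^2+c^2k^2)$ order by order in some effective couplings. In two dimensions it assumes that these couplings stay small, while a one-loop computation drives them to values of order one. The later analysis [7] is confined to a finite range of lengths for the same reason.

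Beyond perturbation theory, Bogoliubov's spectrum has been derived in limits where the interaction is scaled with the size of the system [8, 9, 10]. Condensation in the thermodynamic limit is the subject of the recent preprint [11]. For reflection positive models, long range order is classical [12, 13], and suitably constructed Goldstone excitations have energy of order $|k|$ [14]. The Lee–Yang property gives a gap proportional to the symmetry breaking field [15, 16]. None of these results gives a sharp pole or identifies its velocity. The closest theorem we know is due to Dario and Wu [17], who found the exact asymptotics of the two point function of the classical Villain model.

Here we prove the statement of Gavoret and Nozières for a quantum system of bosons at fixed coupling, in every dimension $d\ge2$. No expansion is used.

### The model

We consider the phase-only Bose–Hubbard model, or Josephson junction array, which describes lattice bosons at large filling [18]. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, and let $n_x\in\mathbb Z$ be the occupation of the site $x$, counted from a reference value. On $\ell^2(\mathbb Z^\Lambda)$ the operator $S_x=e^{i\theta_x}$ removes a boson: $(S_x\psi)(n)=\psi(n+e_x)$. The Hamiltonian is

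$$H=\sum_x\Big(\frac U2n_x^2-\mu n_x\Big)-\sum_{\langle xy\rangle}(S_x^*S_y+S_y^*S_x)-h\sum_x(S_x+S_x^*).$$

The chemical potential $\mu\in\mathbb R$ is arbitrary, so we assume no particle–hole symmetry. The field $h$ selects the phase of the condensate and acts as an infrared cutoff. **Throughout, $d\ge2$, $0<h\le1$ and $L\ge h^{-2d}$.** All bounds are uniform in $L$ and $\mu$.

Let $\Psi>0$ be the normalized ground state, $E$ its energy, and $\bar H=H-E$. The order parameter, the compressibility and the superfluid stiffness are

$$\sigma=\langle S_x\rangle,\qquad \kappa=\partial_\mu\langle n_x\rangle,\qquad \rho_s=|\Lambda|^{-1}\partial_\vartheta^2E\big|_{\vartheta=0},$$

where $\vartheta$ is a phase added to the hopping on every bond in the first direction. For a local operator $A_x$ we put $\hat A_k=|\Lambda|^{-1/2}\sum_xe^{ik\cdot x}(A_x-\langle A_x\rangle)$. Its two point Schwinger function is

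$$G_A(k_0,k)=\langle\hat A_k\Psi,(\bar H+ik_0)^{-1}\hat A_k\Psi\rangle+\langle\hat A_k^*\Psi,(\bar H-ik_0)^{-1}\hat A_k^*\Psi\rangle .$$

### Main results

There is $U_d>0$ such that the following holds for every fixed $0<U\le U_d$.

**Main Result (1).** *The spectral gap of $H$ is at least $\sqrt{Uh}/8$. Moreover $\sigma$, $U\kappa$ and $\rho_s/2$ are all $1+O(\sqrt U)$.*

**Main Result (2).** *Define $\omega_k>0$ by $\kappa\,\omega_k^2=\rho_sk^2+2\sigma h$, and fix any $\bar p<\infty$. As $h\to0$, uniformly for $|k_0|+|k|\le\bar p\sqrt h$,*

$$G_S(k_0,k)\simeq\frac{\sigma^2}{\kappa k_0^2+\rho_sk^2+2\sigma h},\qquad G_n(k_0,k)\simeq\frac{\kappa\,\omega_k^2}{k_0^2+\omega_k^2},$$

$$\|\hat S_k\Psi\|^2\simeq\frac{\sigma^2}{2\kappa\omega_k},\qquad\|\hat n_k\Psi\|^2\simeq\frac{\kappa\omega_k}2,$$

*where $\simeq$ means that the ratio tends to one. After normalization, $\hat S_k\Psi$ and $\hat n_k\Psi$ agree, up to phases and errors $o(1)$ in norm, with a single vector whose excitation energy lies in $[(1-o(1))\omega_k,(1+o(1))\omega_k]$.*

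**Main Result (3).** *There are $\alpha,C>0$ such that, for $h'\le h$ and $L\ge h'^{-2d}$,*

$$|\sigma(h)-\sigma(h')|+|\kappa(h)-\kappa(h')|\le Ch^\alpha,\qquad\rho_s(h')\le\rho_s(h)+Ch^\alpha .$$

*Let $L\to\infty$ along any sequence on which $\sigma,\kappa,\rho_s$ converge for all rational $h$. Then these three functions have positive limits as $h\to0$. Finally, $\sigma(h)-\sigma(h/2)\ge C^{-1}h^{(d-1)/2}$ for small $h$ and $L\ge(h/2)^{-2d}$.*

Since $\bar p$ is arbitrary, Main Result (2) also holds for some $\bar p(h)\to\infty$. In the part of this range where $k_0^2+k^2\gg h$ it reads

$$G_S(k_0,k)\simeq\frac{\mathcal A}{k_0^2+c^2k^2},\qquad\mathcal A=\frac{\sigma^2}\kappa,\qquad c^2=\frac{\rho_s}\kappa .$$

This is the form found in [6], with both constants identified exactly. In $d=2$, the last bound of Main Result (3) says that the longitudinal susceptibility $\partial_h\sigma$, averaged over $[h/2,h]$, diverges at least like $h^{-1/2}$. This is the rate predicted in [5, 6]; see [19] for classical spins.

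We stress two limitations. The model is not the continuum gas of [6]. Also, the momentum and the cutoff go to zero together; we do not treat the limit $h\to0$ at fixed $k$.

### Summary

In sec. 1 we fix the notation. In sec. 2 we bound the second differences of $\log\Psi$ from both sides, for every configuration, and deduce the gap. One bound is the Lorentzian property of [20], proved as in [21]. The other comes from a matrix maximum principle. Together they play the role that log-concavity has in [22].

In sec. 3 we use a Lee–Yang theorem, in the spirit of [23, 24], and a convexity property of hyperbolic polynomials [25]. They show that the response of $\log\Psi$ to slow fields is asymptotically linear in $n$, which forces a single mode. In sec. 4 Ward identities and locality determine its energy and weight. In sec. 5 we follow the effective parameters as $h\to0$. Two technical lemmas are in the appendix.

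## 1. The model

### 1.1 Notations

We add a vertex $o$, with $e_o=0$ and $S_o=1$. The letters $x,y$ run over $\Lambda$, and $a,b$ over $\Lambda\cup\{o\}$. We set $J_{xy}=1$ for neighbours, $J_{xo}=J_{ox}=h$, and $J_{ab}=0$ otherwise. Then

$$(H\psi)(n)=\mathcal V(n)\psi(n)-\sum_{a,b}J_{ab}\psi(n^{ab}),\qquad n^{ab}=n-e_a+e_b,$$

where $\mathcal V$ is the first sum in $H$. We write $N=\sum_xn_x$ and $n(f)=\sum_xf_xn_x$.

We use some standard finite volume consequences of the Feynman–Kac formula. For $t>0$, $e^{-tH}$ maps bounded functions continuously into functions decaying faster than any exponential, and $e^{-t\bar H}1$ tends to a positive multiple of $\Psi$. Trotter products of the factors $e^{-\tau\mathcal V}$ and $1+\tau J_{ab}S_a^{-1}S_b$ converge pointwise, also for complex or time dependent coefficients, by dominated convergence in the sum over paths.

Let $\mathbb E$ be the expectation for the measure $\Psi^2$. Put $r_a(n)=\Psi(n+e_a)/\Psi(n)$ and $D_aF(n)=F(n+e_a)-F(n)$. For real $F$,

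$$\mathcal E(F):=\langle F\Psi,\bar HF\Psi\rangle=\tfrac12\sum_{a,b}J_{ab}\,\mathbb E\big[r_ar_b(D_aF-D_bF)^2\big].\tag{1.1}$$

We put $\|F\|_{-1}=\|\bar H^{-1/2}(F-\mathbb EF)\Psi\|$, so that $\operatorname{Var}F\le\|F\|_{-1}\mathcal E(F)^{1/2}$.

Let $\xi=h^{-1/2}$. Constants $C$ depend only on $d,U,\bar p$. The letter $\alpha$ denotes a positive numerical exponent, which may change from line to line. We write $X\approx Y$ for $\|X-Y\|\le C\xi^{-\alpha}$.

### 1.2 Sum rules

The longitudinal and transverse fields are $S^l_x=\cos\theta_x$ and $S^t_x=\sin\theta_x$. They satisfy $[n_x,S^t_x]=iS^l_x$ and $[n_x,S^l_x]=-iS^t_x$. For a smooth real function $O$ of the angles,

$$\langle O\Psi,\bar HO\Psi\rangle=\tfrac12\langle[O,[H,O]]\rangle=\tfrac U2\sum_x\langle(\partial_{\theta_x}O)^2\rangle.\tag{1.2}$$

For a given $k$ we introduce the rescaled quantities

$$p=\xi k,\quad\tilde H=\xi\bar H,\quad\mathbf t=\xi^{-1/2}\hat S^t_k\Psi,\quad\mathbf l=\xi^{-1/2}\hat S^l_k\Psi,\quad\mathbf n=\xi^{1/2}\hat n_k\Psi .$$

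From (1.2), (1.1) and $\mathbb Er_a^2=1$ we get

$$\langle\mathbf t,\tilde H\mathbf t\rangle\le U/2,\qquad\langle\mathbf l,\tilde H\mathbf l\rangle\le U/2,\qquad\langle\mathbf n,\tilde H\mathbf n\rangle\le1+p^2.\tag{1.3}$$

The vector $S^t_x\Psi$ is imaginary, while $n_y\Psi$ and $S^l_y\Psi$ are real. Their scalar products are therefore half of the expected commutators:

$$\langle\mathbf t,\mathbf n\rangle=-i\sigma/2,\qquad\langle\mathbf t,\mathbf l\rangle=0.\tag{1.4}$$

## 2. Analysis of the ground state

### 2.1 Bounds on the second differences

To a positive function $\psi$ we associate the matrices $M_{ab}(n)=\psi(n+e_a+e_b)$. They satisfy

$$M_{a\,\cdot}(n^{ab})=M_{b\,\cdot}(n).\tag{2.1}$$

We call $\psi$ *hyperbolic* if every $M(n)$ has exactly one positive eigenvalue. In that case

$$(v\cdot Mv)(g\cdot Mg)\le(v\cdot Mg)^2\qquad\text{for all real }g\text{ and all }v\ge0.\tag{2.2}$$

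Let $Q=\sqrt{2U}(-\Delta+h)^{-1/2}$, extended by zero at $o$, and $q=Q_{xx}$. Since $1/|k|$ is integrable for $d\ge2$, we have $q\le C_d\sqrt U$. In this section $\circ$ is the entrywise product, $1$ is the matrix of ones, and $e^Q$, $\sinh Q$ are taken entrywise. The symbol $\preceq$ is the order of quadratic forms.

**Lemma 2.1.** *If $q$ is smaller than a numerical constant, then $\Psi$ is hyperbolic and $P(n):=M(n)\circ e^Q\succeq0$ for every $n$.*

*Proof.* Continue the on-site potential linearly outside a large interval $[-R,R]$. Its second differences then lie in $[0,U]$. Call the new Hamiltonian $H_R$. It suffices to prove both claims for $\psi_t=e^{-tH_R}1$, and then let $R\to\infty$ and $t\to\infty$.

*Hyperbolicity.* The constant function is hyperbolic. The property is preserved by shifts and by positive pointwise limits. Multiplication by $e^{-\tau v(n_x)}$, with $v$ convex, lowers one diagonal entry of $M$ and conjugates by a positive diagonal matrix, so it also preserves the property.

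Next consider $\sum_av_aS_a\psi$ with $v>0$. Its matrix is $A=\sum_av_aM(n+e_a)$. Since $v\cdot M(n+e_a)g=(Ag)_a$, (2.2) gives $A\preceq AW^{-1}A$, where $W=\operatorname{diag}((Av)_a/v_a)$. So the eigenvalues of $W^{-1/2}AW^{-1/2}$ satisfy $\lambda\le\lambda^2$. Its Perron eigenvalue is $1$, with eigenvector $W^{1/2}v$. All the others are smaller than $1$, hence nonpositive.

By a limit, $1+\tau S_a^{-1}S_b=S_a^{-1}(S_a+\tau S_b)$ preserves hyperbolicity. Trotter's formula shows that $\psi_t$ is hyperbolic.

*Reduction to a touching point.* Write $Q_{ab}=u_a\cdot u_b$, with $u_o=0$ and $|u_a|^2\le q$. Let $\hat P_{ab}=P_{ab}(P_{aa}P_{bb})^{-1/2}$. At $t=0$ this is the Gaussian kernel $e^{-|u_a-u_b|^2/2}$ on distinct points, which is positive definite.

The truncated potential is Lipschitz. By the Feynman–Kac formula, the ratios $\psi_t(n\pm e_x)/\psi_t(n)$ are therefore bounded, uniformly in $n$, on bounded time intervals. By the evolution equation, so are their first two time derivatives.

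Suppose that $\inf_n\lambda_{\min}(\hat P_t(n))$ first vanishes at a time $t_*>0$, along a sequence $n_j$. A subsequence of $\psi_t(n_j+\cdot)/\psi_t(n_j)$ converges in $C^1[0,t_*]$ at each point. The limit is positive and hyperbolic. It solves an equation of the same form, with an added time dependent constant, and with on-site potentials whose second differences lie in $[0,U]$.

For this limit all the matrices $P$ are nonnegative up to time $t_*$. At time $t_*$ we have $P(n)g=0$ for some $n$ and some $g\ne0$. Hence $g\cdot\dot Pg\le0$ there.

*The contradiction.* Put $\hat g_x=P_{xx}^{1/2}g_x$. This vector of $\ell^2(\Lambda)$ is not zero, because $P_{oo}>0$. In the evolution equation, the terms of the potential that are of the form $\beta_a+\beta_b$ drop out, because $Pg=0$. Thus

$$g\cdot\dot Pg\ge\sum_{a,b}J_{ab}\,g\cdot P(n^{ab})g-U\|\hat g\|^2 .$$

The Cauchy–Schwarz inequality for $P(n^{ab})$, together with (2.1) and $Pg=0$, gives

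$$g\cdot P(n^{ab})g\ge\frac{(P(n^{ab})g)_a^2}{P_{aa}(n^{ab})}=\frac{P_{bb}\,X_{ab}^2}{M_{ab}\,e^{Q_{aa}}},\qquad X_{ab}=\sum_x\hat P_{bx}\big(e^{Q_{ax}-Q_{bx}}-1\big)\hat g_x .$$

The coefficients of $X_{ab}^2$ and $X_{ba}^2$ have product at least $e^{-4q}$, since $P_{aa}P_{bb}\ge P_{ab}^2$. Therefore

$$g\cdot\dot Pg\ge e^{-2q}\sum_{a,b}J_{ab}|X_{ab}X_{ba}|-U\|\hat g\|^2.\tag{2.3}$$

We compare $X$ with $X^0_{ab}=\sum_x(Q_{ax}-Q_{bx})\hat g_x=-X^0_{ba}$. By the definition of $Q$, we have $\sum_{a,b}J_{ab}(X^0_{ab})^2=4U\|\hat g\|^2$ for every $\hat g$. The kernel of $X$ is that of $X^0$ multiplied entrywise by

$$\hat P_{bx}\int_0^1e^{s(u_a-u_b)\cdot u_x}\,ds .$$

Recall Schur's theorem: entrywise multiplication by scalar products $\zeta_i\cdot\zeta'_j$ changes the operator norm by a factor of at most $\max|\zeta_i|\max|\zeta'_j|$. In this multiplier norm the integral is $1+O(q)$.

For the other factor write $\hat P_{ab}=w_a\cdot w_b$ with unit vectors, and put $w_a'=w_a-w_o$. Hyperbolicity gives $\hat P_{ao}\ge e^{-q/2}$, so $|w'_a|^2\le q$. Then

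$$\hat P_{bx}=1+w_b'\cdot w_x'-\tfrac12|w'_b|^2-\tfrac12|w'_x|^2$$

is also $1+O(q)$ as a multiplier. Hence $\sum J_{ab}(X_{ab}-X_{ab}^0)^2=O(q^2)\,U\|\hat g\|^2$. The right side of (2.3) is at least $(3-O(q))U\|\hat g\|^2>0$, a contradiction. ∎

Define matrices $K(n)$ and $\Theta(n)$ on $\Lambda$ by

$$1-K_{xy}=\frac{\Psi(n+e_x+e_y)\Psi(n)}{\Psi(n+e_x)\Psi(n+e_y)},\qquad\Theta_{xy}=\frac{K_{xy}}{1-K_{xy}} .$$

**Lemma 2.2.** *For small $q$, every $n$ and every $m\in\mathbb Z$,*

$$0\preceq K\preceq2Q,\quad0\preceq\Theta\preceq3Q,\quad1-K_{xx}\ge e^{-q},\quad\mathbb Er_x^{2m}\le e^{qm(m-1)},\quad\sigma\ge e^{-q/2}.$$

*Proof.* Taking Schur complements at $o$ in Lemma 2.1 gives $K\succeq0$ and $T:=(1-K)\circ e^Q\succeq1$. This proves the third bound. Also $T\preceq e^Q$ and $e^{-Q}\succeq1-\sinh Q$, so

$$K=1-T\circ e^{-Q}\preceq e^Q\circ\sinh Q .$$

The symbol $1/\hat Q(k)$ is subadditive, so $\hat Q(k')\hat Q(k-k')\le\hat Q(k)[\hat Q(k')+\hat Q(k-k')]$. Averaging over $k'$ gives $Q\circ Q\preceq2qQ$, and then $Q^{\circ j}\preceq(2q)^{j-1}Q$. The first two bounds follow, since $\Theta=\sum_{j\ge1}K^{\circ j}$.

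The second differences of $j\mapsto\log\Psi(n+je_x)$ are at least $-q$. Hence $r_x^m\le e^{qm(m-1)/2}\Psi(n+me_x)/\Psi(n)$, which gives the fourth bound. For the same reason $\Psi(n+e_x)+\Psi(n-e_x)\ge2e^{-q/2}\Psi(n)$, which gives the last one. ∎

### 2.2 The gap and the static response

**Lemma 2.3.** *The gap of $H$ is at least $\sqrt{Uh}/8$. For every real $A$ of polynomial growth,*

$$\|A\|_{-1}^2\le\frac{e^q}{2U}\sum_x\mathbb E(D_xA)^2.\tag{2.4}$$

*Proof.* Let $\beta$ be the diagonal matrix with entries $\mathcal V(n+e_a)-\mathcal V(n)$. The equation $\bar H\Psi=0$ gives, for every vector $g$,

$$\sum_{a,b}J_{ab}\,g\cdot M(n^{ab})g=g\cdot(\mathcal V-E+2\beta)Mg+U\sum_xM_{xx}g_x^2.\tag{2.5}$$

We first show that $M$ is invertible. Here $\Pi$ denotes a polynomially bounded function of $n$, which may depend on all parameters. The eigenvalue equation gives $\Psi(n\pm e_x)\le\Pi\,\Psi(n)$. By (2.1) and (2.2), $g\cdot M(n^{ab})g\le(Mg)_b^2/M_{ab}$. So (2.5) implies $\Psi\sum_xg_x^2\le\Pi|g||Mg|$. The component $g_o$ is controlled by $(Mg)_o$ and the other components. Thus $\|M^{-1}\|\le\Pi/\Psi$.

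Let $\Phi=F\Psi$ be real and rapidly decreasing, and write $\bar H\Phi=A\Psi$. Set

$$\phi_a(n)=\Phi(n+e_a),\qquad g=M^{-1}\phi,\qquad\Gamma=g\cdot\phi .$$

Denoting by a prime the evaluation at $n^{ab}$, we have

$$\Gamma'=2g\cdot\phi'-g\cdot M'g+(g'-g)\cdot M'(g'-g).$$

By (2.1), the $a$ component of $M'(g'-g)$ equals $\phi_b-(Mg)_b=0$. So by (2.2) the last term is nonpositive. We sum with the weights $J_{ab}$, and use (2.5) and the equation for $\Phi$. The terms containing $\beta$ cancel, and

$$\bar H\Gamma\ge2\sum_ag_a\,(A\Psi)(n+e_a)+U\sum_xM_{xx}g_x^2 .$$

Now multiply by $\Psi$ and sum over $n$. All sums converge absolutely, by the bound on $M^{-1}$, and the left side vanishes. Put $\tilde g_x=r_xg_x$. The equation $Mg=\phi$ says that $F=g_o+\sum_x\tilde g_x$ and $DF=-K\tilde g$. We obtain

$$2\,\mathbb E[AF]+Ue^{-q}\,\mathbb E|\tilde g|^2\le-2\,\mathbb E[\tilde g\cdot DA].\tag{2.6}$$

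Eigenfunctions are rapidly decreasing, and $\bar H^{-1}$ preserves rapid decrease on $\Psi^\perp$, because $\mathcal V$ is confining. Completing the square in (2.6) gives (2.4).

For an excited eigenfunction, $A=\gamma F$ and $\tilde g\not\equiv0$. Then (2.6) gives

$$Ue^{-q}\le2\gamma\sup_n\|K\|\le4\gamma\sqrt{2U/h},$$

which is the gap bound for small $q$. ∎

*Proof of Main Result (1).* It remains to bound $\kappa$ and $\rho_s$. At $k=0$, perturbation theory gives $\kappa=2\langle\mathbf n,\tilde H^{-1}\mathbf n\rangle$. So $\kappa\le e^q/U$ by (2.4). By (1.3), (1.4) and Cauchy–Schwarz, $\kappa\ge\sigma^2/U$.

Let $x'$ be the neighbour of $x$ in the first direction, and let $\eta_{ab}$ be the antisymmetric function equal to $1$ on the pairs $(x,x')$ and to $0$ on the other bonds. Second order perturbation theory gives

$$|\Lambda|\rho_s=\inf_F\sum_{a,b}J_{ab}\,\mathbb E\big[r_ar_b(\eta_{ab}+D_bF-D_aF)^2\big].$$

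Taking $F=0$ gives $\rho_s\le2$. On the other hand $\sum_x(1+D_{x'}F-D_xF)=|\Lambda|$, and $\mathbb E(r_xr_{x'})^{-1}\le e^{2q}$. So Cauchy–Schwarz gives $\rho_s\ge2e^{-2q}$. ∎

From now on we use freely that $\tilde H\ge\sqrt U/8$ on $\Psi^\perp$. By Hölder's inequality, for fixed $j>0$,

$$\tilde H^{-j}v\approx0\ \text{ and }\ \|\tilde H^{1/2}v\|\le C\quad\Longrightarrow\quad v\approx0.\tag{2.7}$$

## 3. The response to slow fields

### 3.1 A consequence of the Lee–Yang property

Let $u^\pm_x(t)$ be real and continuous in $t\ge0$, with $|u_x^\pm(t)|\le e^{-t/2\xi}$. Define

$$F\Psi=h\int_0^\infty e^{-t\bar H}\sum_x\big(u_x^+(t)S_x+u_x^-(t)S_x^*\big)\Psi\,dt,\qquad Y_x=D_xF.\tag{3.1}$$

By (1.2) and the triangle inequality, $\mathcal E(F)\le Ch|\Lambda|$.

**Lemma 3.1.** *For every $n$ we have $|Y_x|\le1$ and*

$$D_xD_yF=\Theta_{xy}(Y_x+Y_y)-B_{xy},\qquad\text{with }-2\Theta\preceq B\preceq2\Theta.$$

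*Proof.* Let $\psi_w$ be a Trotter product with weights, as defined in the appendix. For $\psi_w$ define $r_x$ and $K$ as above, and put $\mathcal K_{xy}=r_xr_yK_{xy}$. Apply Lemmas A.1 and A.2 to

$$\prod_x(1+z_xS_x/m)^m\,\psi_w(n),$$

as a function of $z$ and $w$. At $z=0$, the $z$-gradient of its logarithm is $r$, and the $z$-Hessian tends to $-\mathcal K$ as $m\to\infty$.

By Lemma A.2, $r$ and $\mathcal K$ are nonincreasing in each weight $w_j$; for $\mathcal K$ this holds in the order of forms. They are homogeneous in $w$, of degrees $-1$ and $-2$. So if all $|\log w_j|\le s$,

$$e^{-s}r(1)\le r(w)\le e^sr(1),\qquad e^{-2s}\mathcal K(1)\preceq\mathcal K(w)\preceq e^{2s}\mathcal K(1).$$

These inequalities pass to continuous time. We first evolve for a long time with $w=1$, which produces $\Psi$. We then evolve with the coefficients $he^{su^+_x(t)}$ of $S_x$ and $he^{su^-_x(t)}$ of $S_x^*$, where $t$ is the time left until the end. We may truncate $u$ at large $t$ and remove the truncation afterwards.

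The derivative of $\log\psi$ at $s=0$ is $F$. The derivative of $\log r_x$ is $Y_x$, so $|Y_x|\le1$. The derivative of $\mathcal K_{xy}$, divided by $r_xr_y$, is

$$K_{xy}(Y_x+Y_y)-(1-K_{xy})D_xD_yF,$$

so this matrix lies between $-2K$ and $2K$. Multiply it entrywise by the nonnegative matrix $1+\Theta$. ∎

### 3.2 The response is asymptotically linear

**Lemma 3.2.** *For $F$ as in (3.1), $\sum_x\operatorname{Var}Y_x\le C\xi^{-1/8}|\Lambda|$.*

*Proof.* Let $\ell=\lfloor\xi^{7/8}\rfloor$. Let $\chi^x$ be the uniform probability vector on $x+[0,\ell)^d$, and put $\bar Y_x=\chi^x\cdot Y$. By (1.1), Lemma 2.2 and $|Y|\le1$,

$$\sum_x\mathbb E(Y_x-\bar Y_x)^2\le2\ell\sum_{\langle xy\rangle}\mathbb E|Y_x-Y_y|\le C\ell\sqrt{|\Lambda|\mathcal E(F)}\le C\xi^{-1/8}|\Lambda|.$$

So it suffices to bound the variance of $\bar Y_x$. By Lemma 3.1,

$$D_a\bar Y_x=\varphi^x_a+Y_a\zeta^x_a,\qquad\varphi^x=(\Theta\operatorname{diag}Y-B)\chi^x,\qquad\zeta^x=\Theta\chi^x,$$

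with all $o$ components equal to zero. By Lemma 2.2, each of $\varphi^x$ and $\zeta^x$ has the form $f^x=Q^{1/2}T\chi^x$, where $T$ is independent of $x$ and $\|T\|\le C\xi^{1/2}$.

Now $\|\chi^x\|^2\le\ell^{-2}$, because $d\ge2$. Also $(-\Delta+h)Q\le C$, and the matrix $(\chi^x_y)$ has norm at most one. Hence, for every $n$,

$$\|f^x\|^2\le C\xi^{1/4},\qquad\sum_{a,b}J_{ab}(f^x_a-f^x_b)^2\le C\xi^{-3/4},\qquad\sum_x(f^x_a)^2\le C\xi.\tag{3.2}$$

The first bound and (2.4) give $\|\bar Y_x\|_{-1}^2\le C\xi^{1/4}$.

To estimate $\mathcal E(\bar Y_x)$, put $Z_{ab}=\sum_x[(\varphi^x_a-\varphi^x_b)^2+(\zeta^x_a-\zeta^x_b)^2]$. By (3.2),

$$\sum_x(D_a\bar Y_x-D_b\bar Y_x)^2\le3Z_{ab}+C\xi(Y_a-Y_b)^2,$$

and moreover $Z_{ab}\le C\xi$ and $\sum J_{ab}Z_{ab}\le C\xi^{-3/4}|\Lambda|$. We split according to whether $r_ar_b\le\xi^{1/4}$, and use $\mathbb E(r_ar_b)^9\le C$. This gives

$$\mathbb E[r_ar_bZ_{ab}]\le\xi^{1/4}\,\mathbb EZ_{ab}+C\xi^{-1}.$$

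Consequently

$$\sum_x\mathcal E(\bar Y_x)\le C\xi^{-1/2}|\Lambda|+C\xi\,\mathcal E(F)\le C\xi^{-1/2}|\Lambda|.$$

Finally, $\sum_x\operatorname{Var}\bar Y_x\le\sum_x\|\bar Y_x\|_{-1}\mathcal E(\bar Y_x)^{1/2}\le C\xi^{1/8-1/4}|\Lambda|$. ∎

### 3.3 A single mode

**Lemma 3.3.** *For $|p|\le\bar p$ there are numbers $\Omega=\Omega_k$ and $Z=Z_k=\|\mathbf t\|^2$ in $[C^{-1},C]$ such that*

$$\phi(\tilde H)\mathbf t\approx\phi(\Omega)\mathbf t,\qquad\mathbf n\approx\frac\sigma{2iZ}\,\mathbf t,\qquad\mathbf l\approx0 .$$

*Here $\phi$ is any bounded Lipschitz function on $[\sqrt U/8,\infty)$, and the constant depends on its bounds.*

*Proof.* For $F$ as in (3.1) define

$$y_x=\frac1\sigma\,\mathbb E[r_xY_x]=\frac{2i}\sigma\langle S_x^t\Psi,F\Psi\rangle .$$

Since $\mathbb Er_x=\sigma$ and $\mathbb Er_x^2=1$, we have $\mathbb E(Y_x-y_x)^2\le C\operatorname{Var}Y_x$. By (2.4) and Lemma 3.2,

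$$\|F-n(y)\|_{-1}^2\le C\xi^{-1/8}|\Lambda|.$$

By linearity this also holds for complex $u$. Put $\mathcal R=(1+\tilde H)^{-1}$. Choose $u^\pm_x(t)$ proportional to $e^{ik\cdot x}e^{-t/\xi}$, or to $e^{ik\cdot x}(t/\xi)e^{-t/\xi}$. Up to a multiple of $\Psi$, we can then obtain $F\Psi=\xi^{-1/2}|\Lambda|^{1/2}v$, where $v$ is any of $\mathcal R\mathbf t$, $\mathcal R^2\mathbf t$, $\mathcal R\mathbf l$.

By translation invariance, $y_x=(2i/\sigma)e^{ik\cdot x}\langle\mathbf t,v\rangle$. The estimate becomes

$$\Big\|\tilde H^{-1/2}\Big(v-\frac{2i}\sigma\langle\mathbf t,v\rangle\,\mathbf n\Big)\Big\|\le C\xi^{-1/16}.\tag{3.3}$$

Put $a_j=\langle\mathbf t,\mathcal R^j\mathbf t\rangle$. By (1.3) and the gap, $Z\le C$. By (1.4), $\sigma^2/4\le a_1\langle\mathbf n,(1+\tilde H)\mathbf n\rangle$, so $a_1\ge C^{-1}$. Also $a_2\ge a_1^2/Z$ and $Z\ge a_1$. Define $1+\Omega=a_1/a_2$; then $\sqrt U/8\le\Omega\le C$.

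The vector $\mathcal R\mathbf t-(1+\Omega)\mathcal R^2\mathbf t$ is orthogonal to $\mathbf t$. So (3.3) and (2.7) give

$$(\tilde H-\Omega)\mathcal R\,\mathbf t\approx0.\tag{3.4}$$

This proves the first claim, because $|\phi(\lambda)-\phi(\Omega)|\le C|\lambda-\Omega|/(1+\lambda)$.

The second claim follows from (3.3) with $v=\mathcal R\mathbf t$, and from (2.7). Lastly, $\langle\mathbf t,\mathcal R\mathbf l\rangle\approx(1+\Omega)^{-1}\langle\mathbf t,\mathbf l\rangle=0$. So (3.3) with $v=\mathcal R\mathbf l$ gives $\mathbf l\approx0$. ∎

## 4. Ward identities

It remains to compute $Z_k$ and $\Omega_k$.

### 4.1 The global identity

Since $[H,N]=-2ih\sum_xS^t_x$, at $k=0$ we have $\tilde H\mathbf n=-2i\mathbf t$. Together with (1.4), this gives

$$\langle\mathbf t,\tilde H^{-1}\mathbf t\rangle=\sigma/4,\qquad\kappa=8\langle\mathbf t,\tilde H^{-3}\mathbf t\rangle .$$

By Lemma 3.3, at $k=0$,

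$$\Omega_0^2\approx\frac{2\sigma}\kappa,\qquad Z_0\Omega_0\approx\frac{\sigma^2}{2\kappa},\qquad\|\mathbf n\|^4\approx\frac{\sigma\kappa}2.\tag{4.1}$$

### 4.2 The local identity

Let $j_x=2\sin(\theta_{x'}-\theta_x)$, and define

$$\Upsilon(k)=2\langle\cos(\theta_{x'}-\theta_x)\rangle-G_j(0,k),\qquad\mathcal G(p)=hG_{S^t}(0,k)=2\langle\mathbf t,\tilde H^{-1}\mathbf t\rangle .$$

Small phases $A_x$ on the bonds $(x,x')$ change the energy by $\frac12\sum_k\Upsilon(k)|\hat A_k|^2$, to second order. In particular $\Upsilon(0)=\rho_s$.

Take $k\ne0$ along the first axis, with $2k\ne0$. Put $f_x=\sqrt2\cos(k\cdot x)$ and $\epsilon(k)=2-2\cos|k|$. Let $H(\vartheta)$ be obtained from $H$ by replacing the field term with $-2h\sum_x\cos(\theta_x-\vartheta f_x)$. A gauge transformation turns $H(\vartheta)$ into $H$ with the bond phases $\vartheta(f_{x'}-f_x)$. Computing the ground state energy per site $e(\vartheta)$ in both ways, we find

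$$e''(0)=\epsilon(k)\Upsilon(k)=h\,\big(2\sigma-4\mathcal G(p)\big).\tag{4.2}$$

### 4.3 Locality

For $A=S^t$ or $A=j$ let

$$\mathcal C_A(x,t)=\langle A_x\Psi,\sin(t\bar H)A_0\Psi\rangle=\tfrac i2\langle[e^{itH}A_xe^{-itH},A_0]\rangle .$$

The Lieb–Robinson bound of [26] holds for arbitrary self-adjoint on-site terms and bounded interactions. It gives

$$|\mathcal C_A(x,t)|\le C\min(1,e^{v|t|-|x|}),\tag{4.3}$$

with $v$ depending only on $d$. For all $p\in\mathbb R^d$ define

$$\mathcal F(p,t)=\xi^{-1}\sum_{x\in(-L/2,L/2]^d}\cos(p\cdot x/\xi)\,\mathcal C_{S^t}(x,\xi t).$$

When $p/\xi$ is a momentum of the torus, $\mathcal F(p,t)=\langle\mathbf t,\sin(t\tilde H)\mathbf t\rangle$. At such points $|\mathcal F|\le C$ and $|\partial_t\mathcal F|\le U/2$.

We claim that, for every $m\ge0$ and all $p$,

$$|\partial_p^m\mathcal F(p,t)|\le C_m(1+|t|)^{C_m}.\tag{4.4}$$

Truncate the sum at $|x|\le(v|t|+1)\xi$. By (4.3), the discarded part obeys (4.4). If the truncation radius is at most $L/8$, the rest is a trigonometric polynomial of low degree that is bounded on the grid. Bernstein's inequality then bounds it and its derivatives everywhere. Otherwise $1+|t|\ge C^{-1}\xi$, and (4.4) follows by summing absolute values.

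Next we use the gap as in [27]. For $\lambda\ge\sqrt U/8$ we can write $1/\lambda=\int_0^\infty W(t)\sin(\lambda t)\,dt$, with $W$ bounded and rapidly decreasing. Therefore $\mathcal G=2\int W\mathcal F\,dt$ extends to an even function on $\mathbb R^d$, with all derivatives bounded uniformly. The same representation and (4.3) give the crude bound $|\Upsilon(k)-\Upsilon(0)|\le C\xi^{d+2}|k|$.

Now $\mathcal G(0)=\sigma/2$, by sec. 4.1. So (4.2) and Taylor's formula give $\Upsilon(k)=-2\partial_{p_1}^2\mathcal G(0)+O(p^2)$ for $0<|p|\le1$ on the first axis. Evaluate this at $|k|=2\pi/L$ and use $L\ge\xi^{4d}$. We conclude that

$$-2\partial_{p_1}^2\mathcal G(0)=\rho_s+O(\xi^{-1}),\qquad\Upsilon(k)=\rho_s+O(p^2+\xi^{-1}).\tag{4.5}$$

### 4.4 Proof of Main Result (2)

We show that, uniformly as $h\to0$,

$$Z_k\Omega_k-\frac{\sigma^2}{2\kappa}\to0,\qquad\Omega_k-\xi\omega_k\to0.\tag{4.6}$$

Consider any sequence of parameters with $h\to0$. Along a subsequence $\sigma,\kappa,\rho_s$ converge, $\mathcal F$ converges locally uniformly, and $\mathcal G$ converges locally in $C^2$. We keep the same symbols for the limits.

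Fix $p$ and let $\xi k\to p$. By Lemma 3.3, every limit point $(Z,\Omega)$ of $(Z_k,\Omega_k)$ satisfies $\mathcal F(p,t)=Z\sin\Omega t$ for all $t$. So the limit point is unique, and defines continuous functions $Z(p),\Omega(p)>0$. By (1.3) and Lemma 3.3,

$$Z\Omega\le U/2,\qquad\frac{\sigma^2\Omega}{4Z}\le1+p^2 .$$

In particular $\Omega^2\le C(1+p^2)$.

By (4.3) and (4.4), the Fourier transform of the tempered distribution $\mathcal F(\cdot,t)$ is supported in the ball of radius $v|t|$. By dominated convergence, in the sense of distributions,

$$Z\Omega=\lim_{t\to0}\frac{\mathcal F(\cdot,t)}t,\qquad Z\Omega^3=\lim_{t\to0}\frac{2\mathcal F(\cdot,t)-\mathcal F(\cdot,2t)}{t^3}.$$

Both functions have Fourier transform supported at the origin, so both are polynomials. The first is bounded, hence constant. The second has degree at most two. By the symmetries of the lattice, $\Omega^2=\Omega(0)^2+c^2p^2$ for some constant $c^2$.

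Using (4.1), we get $Z\Omega=\sigma^2/2\kappa$ and

$$\mathcal G(p)=\frac{2Z}\Omega=\frac{\sigma^2}{2\sigma+\kappa c^2p^2}.$$

Then (4.5) gives $\kappa c^2=\rho_s$. Since the sequence was arbitrary, (4.6) follows.

Finally, Lemma 3.3 gives $\xi^{-1/2}\hat S_k\Psi\approx i\mathbf t$ and $\xi^{-1/2}\hat S_{-k}^*\Psi\approx-i\mathbf t$, and it says that $\mathbf n$ is approximately a multiple of $\mathbf t$. By (3.4), the spectral measure of $\mathbf t$ concentrates at $\Omega_k$. With $p_0=\xi k_0$ we obtain

$$hG_S\approx\frac{2Z\Omega}{\Omega^2+p_0^2},\qquad G_n\approx\frac{\sigma^2}{4Z}\,\frac{2\Omega}{\Omega^2+p_0^2},\qquad\|\mathbf n\|^2\approx\frac{\sigma^2}{4Z}.$$

Inserting (4.6) proves all the claims. ∎

## 5. The flow of the effective parameters

Here we prove Main Result (3). For the first two inequalities it suffices to treat $h'\in[h/2,h]$ with $h$ small, since the errors are summable over dyadic scales.

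### 5.1 The order parameter

At $k=0$, perturbation theory and $\mathbf l\approx0$ give

$$\partial_h\sigma=4\xi^2\langle\mathbf l,\tilde H^{-1}\mathbf l\rangle\le C\xi^{2-\alpha},\qquad|\partial_h\langle n_x\rangle|=2|\partial_\mu\sigma|=4\xi|\langle\mathbf n,\tilde H^{-1}\mathbf l\rangle|\le C\xi^{1-\alpha}.\tag{5.1}$$

The first bound proves the claim for $\sigma$.

### 5.2 The compressibility

We first show that

$$|\partial_\mu\operatorname{Var}N|\le\partial_\mu\langle N\rangle.\tag{5.2}$$

Consider $\mathcal Z(s,s')=\langle\Psi,e^{sN}e^{-t\bar H}e^{s'N}\Psi\rangle$. Up to normalization it is a limit of products $\psi_w(0)$ over three consecutive time intervals. The weights are $e^{-s'}$ on the first interval (including $w_0$), $1$ on the middle one, and $e^s$ on the last.

By the last assertion of Lemma A.2, applied to each weight of the first interval,

$$|\partial_s^2\partial_{s'}\log\mathcal Z|\le\partial_s\partial_{s'}\log\mathcal Z\qquad\text{at }s=s'=0 .$$

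The derivatives pass to the limit, because the approximants are Laplace transforms of positive measures and converge for all real $s,s'$. Twice the integral of this inequality over $t>0$ is (5.2).

Let $I$ be an interval of chemical potentials of length $\xi^{-1-\alpha/2}$, with $\alpha$ as in (5.1). By (5.2) and (5.1), both $\|\mathbf n\|^2=\xi\operatorname{Var}N/|\Lambda|$ and $\sigma$ vary on $I$ by $O(\xi^{-\alpha/2})$. By (4.1), $\kappa(h)$ is constant on $I$ up to an error $\approx0$, and the same holds for $\kappa(h')$.

By (5.1), the densities at $h$ and $h'$ differ by $O(\xi^{-1-\alpha})$ for every $\mu$. So the mean of $\kappa(h)-\kappa(h')$ over $I$ is $O(\xi^{-\alpha/2})$. Hence $\kappa(h)\approx\kappa(h')$.

### 5.3 The stiffness

Take $H(\vartheta)$ as in sec. 4.2, with $|k|\le1/\xi$. For a configuration $m$ let

$$\langle A\rangle_{\vartheta,T}=\frac{\langle\delta_m,e^{-TH(\vartheta)}Ae^{-TH(\vartheta)}\delta_m\rangle}{\langle\delta_m,e^{-2TH(\vartheta)}\delta_m\rangle}.$$

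For complex $|\vartheta|<1$, the weights $e^{-i\vartheta f_x}$ have positive real part. The vector $\delta_m$ is a limit of Gaussian factors applied to the constant function. So Lemma A.1 and Hurwitz's theorem show that the denominator does not vanish. They also show that $\langle1+zS_x^{\pm1}\rangle_{\vartheta,T}\ne0$ for $\operatorname{Re}z>0$.

Thus $\langle S_x^{\pm1}\rangle_{\vartheta,T}$ is holomorphic with nonnegative real part. At $\vartheta=0$ it lies in $[0,1]$. By Harnack's inequality it is bounded on smaller discs, uniformly in all parameters. By Vitali's theorem,

$$\mathcal M(\vartheta)=\lim_{T\to\infty}\frac1{|\Lambda|}\sum_x\langle\cos(\theta_x-\vartheta f_x)\rangle_{\vartheta,T}$$

is holomorphic in the unit disc and uniformly bounded for $|\vartheta|\le1/2$. Near zero it equals $-\frac12\partial_he(\vartheta)$, so it does not depend on $m$. By (4.2) and Cauchy's estimates, for $|\vartheta|\le1/4$,

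$$\mathcal M(\vartheta)=\sigma-\tfrac14\vartheta^2\epsilon(k)\,\partial_h\Upsilon(k)+O(|\vartheta|^3).\tag{5.3}$$

For real $\vartheta$ choose $m$ in the support of a ground state of $H(\vartheta)$. Then $\mathcal M(\vartheta)$ is an expectation in a ground state of $H(\vartheta)$. After the gauge transformation we obtain a state in which $S^l$ has spatial mean $\mathcal M(\vartheta)$. Its energy for $H$ is at most $E+C|\Lambda|/\xi$, because the bond phases are $O(|k|)$.

Use this state as a trial state at the field $h_1=h+\xi^{-1/2}$. Since $\sigma$ increases with the field, the variational principle and sec. 5.1 give

$$\mathcal M(\vartheta)\le\sigma(h_1)+C\xi^{-1/2}\le\sigma+C\xi^{-\alpha}.$$

Taking $\vartheta$ of order $\xi^{-\alpha/3}$ in (5.3), we get $\epsilon(k)\,\partial_h\Upsilon(k)\ge-C\xi^{-\alpha/3}$.

Now choose $|k|$ of order $\xi^{-1-\alpha/12}$, and integrate from $h'$ to $h$. Using (4.5) at both ends, we obtain $\rho_s(h')\le\rho_s(h)+C\xi^{-\alpha/6}$.

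These inequalities pass to the limit $L\to\infty$. They imply that $\sigma,\kappa,\rho_s$ converge as $h\to0$. The limits are positive by Main Result (1).

### 5.4 The longitudinal susceptibility

Let $O=\sum_{|k|\le\sqrt h}\hat S^{t*}_k\hat S^t_k$, and let the field vary in $[h/2,h]$ with $O$ fixed. By Main Result (2), each term has expectation $\simeq\sigma^2/2\kappa\omega_k$. By the inequalities just proved, $\omega_k^2$ decreases by at least $C^{-1}h$ when the field is halved. Hence

$$\langle O\rangle\le C\xi^{1-d}|\Lambda|,\qquad\langle O\rangle_{h/2}-\langle O\rangle_h\ge C^{-1}\xi^{1-d}|\Lambda| .$$

By (1.2), $\langle O\Psi,\bar HO\Psi\rangle\le2U\langle O\rangle$. Perturbation theory, Cauchy–Schwarz and the gap then give

$$|\partial_h\langle O\rangle|\le C\xi\,\langle O\rangle^{1/2}\big(|\Lambda|\,\partial_h\sigma\big)^{1/2}.$$

Integrating over $[h/2,h]$ yields $\xi^{1-d}\le C\xi^{(1-d)/2}\big(\sigma(h)-\sigma(h/2)\big)^{1/2}$. This is the last claim of Main Result (3). ∎

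## 6. Conclusions

### Summary

At fixed weak coupling, in every dimension $d\ge2$, the one-particle and density fluctuations of the model are exhausted in the infrared by one undamped mode. Its velocity is $\sqrt{\rho_s/\kappa}$, and there is no anomalous dimension. In two dimensions this coexists with a divergent longitudinal susceptibility, as the Renormalization Group predicts. The proof never has to follow the effective couplings through the region where they are large.

### Outlook

Three problems remain open here.

1. *The order of the limits.* Lemma 3.1 only allows perturbations as small as the field $h$. Removing the field at fixed momentum needs a further idea.
2. *The whole spectrum.* We have located the spectral weight of the fields. We have not proved a linear lower bound on the entire energy–momentum spectrum.
3. *The Bose–Hubbard model at finite filling, and the continuum gas.* The step (2.3) uses that the hopping amplitude does not depend on the occupations. It would have to be replaced by an estimate that allows for empty regions.

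## A. Technical tools

A *Trotter product with weights* is a function $\psi_w$ obtained from $w_0^{-N}$ by applying finitely many factors

$$e^{-sn_x^2+s'n_x},\qquad1+\tau S_x^{-1}S_y,\qquad1+\tau w_jS_x,\qquad1+\tau w_j^{-1}S_x^{-1}.$$

Here $s\ge0$, $s'\in\mathbb R$ and $\tau>0$, and each factor of the last two types has its own weight $w_j$.

**Lemma A.1.** *$\psi_w(n)$ is a Laurent polynomial in $w$ with nonnegative coefficients, homogeneous of degree $-N(n)$. It does not vanish when all the weights have positive real part.*

*Proof.* Only the last assertion needs proof. Let $\mathcal L$ be the class of functions $\psi$ such that

$$\prod_j(1+z_jS_{x_j})\,\psi(n)\ne0$$

for every $n$, every finite (possibly empty) list of sites, and all $\operatorname{Re}z_j\ge0$. This class contains $w_0^{-N}$. It is invariant under shifts and under the factors $1+zS_x$. It is also invariant under $1+zS_x^{-1}=zS_x^{-1}(1+z^{-1}S_x)$, for $\operatorname{Re}z>0$.

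For $\psi\in\mathcal L$ we have $\operatorname{Re}(S_x\psi/\psi)>0$. So $(S_x+\tau S_y)\psi$ never vanishes. Since the shifts commute, $\mathcal L$ is invariant under the hopping factors.

For the Gaussian factor at $x$, first apply all the factors $1+z_jS_{x_j}$ with $x_j\ne x$, which commute with it. The polynomial $\sum_j\binom mj\psi(n+je_x)z^j$ has all its zeros in the open left half plane. Its coefficients are multiplied by a positive constant times $b_j=e^{-sj^2+s''j}$. We use three classical theorems [28].

- By Laguerre's theorem, $\sum_j\binom mjb_jz^j$ has only negative zeros.
- By the Schur–Szegő composition theorem, the zeros of the new polynomial are then positive multiples of points of the open left half plane.
- By the Grace–Walsh–Szegő theorem, its polarization does not vanish when all $\operatorname{Re}z_j\ge0$.

So the Gaussian factors preserve $\mathcal L$. ∎

The next lemma is a known property of hyperbolic polynomials [25]; we include the proof. It applies to $\psi_w(n)$ after multiplication by a monomial, which does not affect the mixed derivatives used above.

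**Lemma A.2.** *Let $\mathcal P$ be a homogeneous polynomial with nonnegative coefficients, and with no zeros when all variables have positive real part. Put $\phi=\partial_i\log\mathcal P$. On the positive orthant, $\phi$ is convex and nonincreasing in each variable. If a group of variables is multiplied by $e^s$, then $|\partial_s^2\phi|\le-\partial_s\phi$.*

*Proof.* By homogeneity, $\mathcal P$ has no zeros when all variables lie in the upper half plane. So $\operatorname{Im}\phi\le0$ there. Fix $w>0$ and a real vector $v$. The real rational function $\lambda\mapsto\phi(\lambda w+v)$ has nonpositive imaginary part in the upper half plane, and it vanishes at infinity. Hence it equals $\sum_jc_j/(\lambda-\lambda_j)$, with $c_j\ge0$ and $\lambda_j$ real. By homogeneity,

$$\phi(w+tv)=\sum_j\frac{c_j}{1-t\lambda_j}.$$

This is convex at $t=0$.

If $0\le v\le w$, then $\lambda w+v$ has all entries of one sign for $\lambda\notin[-1,0]$. So $\lambda_j\in[-1,0]$, and $\partial_v\phi=\sum_jc_j\lambda_j\le0$. For $v$ the restriction of $w$ to a group of variables,

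$$\partial_s\phi=\sum_jc_j\lambda_j,\qquad\partial_s^2\phi=\sum_jc_j\lambda_j(1+2\lambda_j),$$

which gives the last assertion. ∎
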